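\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}{Theorem}
\newcommand{\RR}{\mathbf R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bd}{\mathbf d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\epsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divr}{div}
\DeclareMathOperator{\spt}{spt}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \emph{#2.}}

\title{Transverse Singularities of General Stationary Varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an epsilon regularity theorem for arbitrary stationary integral $n$-varifolds near a union of $N$ distinct multiplicity one half-planes with a common $(n-1)$-dimensional axis. If the cross-section of the cone is rigid as a geodesic net, then one point of density $N/2$ forces the varifold to consist of $N$ analytic sheets with a common analytic boundary. No graph, stability, topological or no-gaps hypothesis is made. For $N=4$ we determine exactly the cones for which this conclusion holds. In codimension one they are the pairs of hyperplanes whose angle is not $\pi/3$. We also prove uniqueness of tangent cones for every pair of distinct hyperplanes and, in any codimension, for every union of four distinct half-planes that is not a pair of planes.
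\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

Among the simplest singular tangent cones of a stationary integral $n$-varifold in $\RR^{n+k}$ are the unions of $N\ge3$ distinct multiplicity one half-planes with a common boundary. Simon (\cite{Sim93}) showed how to analyse a varifold near such a cone when it has no \emph{gaps}, that is, when points of density at least $N/2$ occur near every point of the axis (see also \cite{CES}). For $N=3$ there are never any gaps. For $N=4$ there can be, since Scherk's singly periodic surfaces are smooth and converge to a pair of planes.

Later work has controlled the gaps by adding hypotheses, such as stability in codimension one (\cite{Wic14}, \cite{MW24}) or area minimization modulo $p$ (\cite{DHMSS}). Becker-Kahn (\cite{BK17}) treated $N=4$ in arbitrary codimension for two-valued Lipschitz graphs. Becker-Kahn, Minter and Wickramasekera (\cite{BKMW}) replaced the graph hypothesis by a topological separation condition in the gaps, and also treated multiplicity two planes (see \cite{KMW} for the branch set). For general stationary integral varifolds, the bound $n-1$ for the dimension of the singular set was obtained in the recent preprint \cite{OAI}, but such a bound does not describe the varifold near a given singular point.

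Here we assume nothing about the gaps. Call the cone \emph{rigid} if the only geodesic nets with the same asymptotic directions as its cross-section are the translates of that cross-section. In outline, our results are these.

\medskip
\noindent\textbf{Theorem 1.} \emph{A stationary integral varifold that is close to a rigid cone and has one point of density at least $N/2$ is a union of $N$ analytic sheets with a common analytic boundary.}

\medskip
\noindent\textbf{Theorem 2.} \emph{A rigid cone, and more generally a cone whose cross-section can only be deformed `to one side', is the unique tangent cone wherever it occurs as a tangent cone.}

\medskip
\noindent\textbf{Theorem 3.} \emph{A union of four half-planes is rigid unless two of them meet at angle $2\pi/3$, or it is a pair of planes and $k\ge2$. Theorem 1 fails for all of these exceptions. Theorem 2 applies unless the cone is a pair of planes and $k\ge2$.}

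\medskip
\noindent\textbf{Theorem 4.} \emph{For every even $N\ge4$, almost every cone near a plane of multiplicity $N/2$ is rigid.}

\medskip
The main new tool is a doubling inequality for a measure $\mu$ on the axis that records the width of the non-graphical part of the varifold (Lemma \ref{key}). It comes from a conservation law for the tilt of the tangent planes relative to the axis. Near a point of density $N/2$ the measure $\mu$ decays faster than the inequality permits, and we deduce that it vanishes. The conservation law is useful only if its errors are small compared with $\mu$, however small $\mu$ is. We achieve this by comparing the varifold with an exact curved solution.

Several ingredients come from earlier work. Lemma \ref{L2} and the blow-up method are adapted from \cite{Sim93}. The coordinates of Section 3 are a variant of the partial hodograph transformation of \cite{KNS} and \cite{Kru}. Subtracting a curved background is the idea behind Almgren's center manifold (\cite{Alm}). The work closest in method is Bi's classification of properly embedded minimal surfaces in $\RR^3$ with density two at infinity (\cite{Bi}). There, for blow-downs converging to a pair of planes, graphs are extended down to a Lipschitz stopping function by means of translation invariant limits, and the same tilt is shown to be conserved along the axis in the limit.

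\section{Notation and Main Theorems}

\subsection{Basic Notation}
Let $n\ge2$, $k\ge1$ and $m=n-1$. We write $X=(x,y)\in\RR^{k+1}\times\RR^m$ and identify $x$ with $(x,0)$. Balls in $\RR^{n+k}$ are denoted by $B_\rho(X)$, balls in $\RR^m$ by $D_\rho(y)$, and
\[
B^+_\rho(y_0)=\{(r,y):r\ge0,\ r^2+|y-y_0|^2<\rho^2\}.
\]
The centre is omitted when it is $0$. We put $\eta_{Z,\rho}(X)=(X-Z)/\rho$.

Throughout, $V$ is a stationary integral $n$-varifold. Its density is $\Theta_V(X)$, and $\Theta_V(X,\rho)$ is its density ratio in $B_\rho(X)$. We fix a metric $\bd_R$ inducing varifold convergence in $B_R$. We use the monotonicity formula, the Constancy Theorem, Allard's regularity and compactness theorems and the stratification of the singular set (\cite{All}, \cite{Sim83}, \cite{Alm}). By mollification, the first variation formula holds for compactly supported Lipschitz vector fields.

Let $\perp$ denote projection onto the normal space of the varifold. With $e_1,\dots,e_m$ the coordinate vectors of $\RR^m$, set
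\[
T_{ab}=e_a^\perp\cdot e_b^\perp,\qquad t=\operatorname{tr}T .
\]
The matrix $T$ is non-negative. The tangential divergences of the fields $x$ and $(0,\psi(y))$ are
\begin{equation}\label{div}
1+t\qquad\text{and}\qquad\divr\psi-T:\nabla\psi .
\end{equation}

\subsection{Cones and Nets}
Let $\omega_1,\dots,\omega_N\in\RR^{k+1}$, $N\ge3$, be distinct unit vectors with sum zero. Let $\bC_0$ be the sum of the rays in these directions, and let $\bC=\bC_0\times\RR^m$. We write $\cC_N$ for the set of all such cones and their rotations. A \emph{triple junction} of $V$ is a point at which some tangent cone lies in $\cC_3$.

A \emph{net} for $\bC$ is a stationary integral $1$-varifold in $\RR^{k+1}$ which, outside a compact set, consists of $N$ multiplicity one rays in the directions $\omega_i$, called its \emph{ends}. By \cite{AA}, a net is a finite graph with straight edges and integer multiplicities. The $i$-th end lies on a line $o_i+\RR\omega_i$ with $o_i\perp\omega_i$, and we call $o=(o_1,\dots,o_N)$ the \emph{offset}. Every net has exactly one translate that is \emph{centred}, meaning that $\sum o_i=0$.

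We call $\bC$ \emph{rigid} if $\bC_0$ is the only centred net. We call $\bC$ \emph{one-sided} if $\bC_0$ is the only net with offset zero and there is $b\in(\RR^{k+1})^N$ such that
\begin{equation}\label{onesided}
|o|\le b\cdot o\quad\text{for the offset $o$ of every centred net.}
\end{equation}
Rigid cones are one-sided. Constants $c$ depend only on $n$, $k$ and $\bC$ unless we say otherwise.

\subsection{Main Results}
In Theorems \ref{one} and \ref{two} we write $E^2=\int_{B_1}\dist^2(X,\spt\|\bC\|)\,d\|V\|$.

\begin{theorem}\label{one}
For $\bC\in\cC_N$ there is $\eps>0$ with the following property. Let $V$ be a stationary integral $n$-varifold in $B_2$ with $\bd_2(V,\bC)<\eps$ and $\Theta_V(0)\ge N/2$. Assume that either
\begin{enumerate}
\item[(a)] $\bC$ is rigid, or
\item[(b)] $N=4$, $\bC$ is one-sided and $V$ has no triple junctions.
\end{enumerate}
Then $V\res B_{1/2}=\sum_{i=1}^N|M_i|$, where the $M_i$ are analytic embedded minimal submanifolds with boundary. They meet only along their common boundary in $B_{1/2}$, which is the graph of an analytic function $\varphi$ on the axis, and $\|\varphi\|_{C^l}\le c_lE$ for every $l$.
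\end{theorem}

\begin{theorem}\label{two}
For one-sided $\bC\in\cC_N$ there are $\eps,\alpha>0$ with the following property. Let $V$ be a stationary integral $n$-varifold in $B_2$ with $\bd_2(V,\bC)<\eps$.
\begin{enumerate}
\item If $\Theta_V(0)\ge N/2$, then $V$ has a unique tangent cone $\bC'$ at $0$. It lies in $\cC_N$, its Hausdorff distance from $\bC$ in $B_1$ is at most $cE$, and
\[
\rho^{-n-2}\int_{B_\rho}\dist^2(X,\spt\|\bC'\|)\,d\|V\|\le cE^2\rho^{2\alpha}\qquad(0<\rho\le1).
\]
\item The set $\{\Theta_V\ge N/2\}\cap B_{1/2}$ lies in a $C^{1,\alpha}$ graph over the axis.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{three}
Let $\bC\in\cC_4$.
\begin{enumerate}
\item $\bC$ is one-sided unless it is a pair of planes and $k\ge2$.
\item If $\bC$ is one-sided, then it is rigid exactly when no two of its half-planes meet at angle $2\pi/3$.
\item If $\bC$ is not rigid, there are stationary integral varifolds arbitrarily close to $\bC$, with density $2$ at the origin, for which the conclusion of Theorem \ref{one} fails.
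\end{enumerate}
\end{theorem}

\begin{theorem}\label{four}
Let $N\ge4$ be even and let $e\in\RR^{k+1}$ be a unit vector. Consider the non-empty open set of configurations $\omega$ for which $\sum_i|\omega_i\cdot e'|<\sqrt3$ for every unit vector $e'\perp e$. Almost every such configuration defines a rigid cone.
\end{theorem}

Scherk's surfaces show that the density hypothesis in Theorem \ref{one} cannot be dropped. A stationary two-valued Lipschitz graph has no triple junctions. If it is close to a cone in $\cC_4$ other than a pair of planes, it has points of density at least two near the origin (\cite[Lemma 2.2, Remark 4.1]{BK17}). So case (b) recovers the structure given by \cite[Theorem 3]{BK17}.

One case with $N=4$ is left open. For a pair of planes with $k\ge2$, Theorem \ref{one} is false, and we do not know whether the tangent cone must be unique without the hypotheses of \cite{BK17} or \cite{BKMW}. In codimension one no case is left open.

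\begin{corollary}\label{hyper}
Let $k=1$, and suppose that a pair of distinct multiplicity one hyperplanes is a tangent cone to $V$ at $Z$. Then it is the only tangent cone at $Z$. If its angle is not $\pi/3$, or if $V$ has no triple junctions near $Z$, then near $Z$ the varifold is the sum of two analytic minimal hypersurfaces that cross transversely. In particular, $Z$ is never an isolated singular point.
\end{corollary}

\section{Nets With Four Ends}

Let $N=4$ and put $A_j=\frac12(\omega_1+\omega_{j+1})$ for $j=1,2,3$. Since the $\omega_i$ are unit vectors with sum zero, the $A_j$ are mutually orthogonal, $\sum|A_j|^2=1$, and $\omega_i=\sum_j\sigma_i^jA_j$, where
\[
\sigma^1=(1,1,-1,-1),\quad\sigma^2=(1,-1,1,-1),\quad\sigma^3=(1,-1,-1,1).
\]
The cone is a pair of planes exactly when some $A_j=0$. Two of its half-planes meet at angle $2\pi/3$ exactly when some $|A_j|=1/2$. In the latter case, for $s>0$, the segment $[-sA_j,sA_j]$ together with the four rays $s\sigma^j_iA_j+\RR_+\omega_i$ is a net $H_j(s)$.

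\begin{lemma}\label{nets}
Every net with four ends is a translate of $\bC_0$, a pair of disjoint lines, or a translate of some $H_j(s)$.
\end{lemma}

\begin{proof}
The density at infinity is $2$. If some point has density at least $2$, the net is a cone about that point by monotonicity. Otherwise all multiplicities are one and all vertices are trivalent. Each component has at least two ends, and a component with two ends is a line. So we may assume that the net is connected.

Suppose that a single edge separates two of the ends from the other two. Take either side and prolong that edge to a ray. The result is stationary, has density $3/2$ at infinity and contains a point of density at least $3/2$, so it is a cone. The net is then a translate of some $H_j(s)$.

Suppose there is no such edge, and orient all edges, with the ends pointing outwards. By Menger's theorem, for each $j$ there are two edge-disjoint paths from the ends with $\sigma^j_i=-1$ to those with $\sigma^j_i=1$. They define a divergence-free flow $f_j$ with values in $\{0,\pm1\}$ that equals $\sigma_i^j$ on the $i$-th end. The vector flow $\phi=\sum f_jA_j$ is divergence-free, satisfies $|\phi|\le1$, and equals $\omega_i$ on the $i$-th end. The unit tangent $\tau$ has the same properties. Summation by parts over the bounded edges $e$, of lengths $l_e$, gives
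\[
\sum_e l_e(\phi_e-\tau_e)\cdot\tau_e=0,
\]
so $\phi=\tau$. Now choose $j$ with $A_j\ne0$. At a trivalent vertex $f_j$ vanishes on one of the three edges, and there $|\phi|<1$. This is a contradiction.
\end{proof}

\section{Graphical Representation}

\subsection{A Variational Problem on the Half-Space}
For $u\in(\RR^{k+1})^N$ put $\kappa(u)=N^{-1}\sum u_i$ and $o(u)=(u_i-\kappa(u))_i$. Define
\[
\cU=\{u:o(u)_i\perp\omega_i\text{ for all }i\},\qquad L=\{u:o(u)=0\}\cong\RR^{k+1}.
\]
Note that $\sum\omega_i\cdot u_i=0$ on $\cU$. The matrix $N^{-1}\sum\omega_i\otimes\omega_i$ has norm less than one. Hence projecting each $u_i$ onto $\omega_i^\perp$ is injective on $\cU$, and by counting dimensions it is an isomorphism $\cU\to\prod\omega_i^\perp$. We give $\cU$ the inner product that makes this an isometry. Then $u=\kappa(u)+o(u)$ is the decomposition along $L$ and $L^\perp$. Also, $L^\perp$ is the tangent space at $\omega$ to the manifold of configurations with sum zero.

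To a $\cU$-valued function $u(r,y)$, $r\ge0$, we associate the maps
\[
U_i^u(r,y)=(r\omega_i+u_i(r,y),y).
\]
We call $u$ \emph{admissible} if $u(0,y)\in L$. If $u$ is admissible with small Lipschitz constant, these maps together parametrize a bi-Lipschitz copy of $\bC$, the \emph{book} of $u$. Let $J$ be the area integrand and put $F(\nabla u)=\sum_iJ(\nabla U_i^u)$. We have $J(\nabla U_i^u)=1+\omega_i\cdot\partial_ru_i+O(|\nabla u|^2)$, and expanding one order further gives
\begin{equation}\label{F}
F(p)=N+\tfrac12|p|^2+O(|p|^3).
\end{equation}
We modify $F$ outside a small ball so that $D^2F$ is everywhere uniformly close to the identity.

An admissible $h\in W^{1,2}(B_1^+)$ is a \emph{solution} if $\int DF(\nabla h)\cdot\nabla\phi=0$ for all admissible $\phi$ with compact support in $B_1^+$. The linearized problem is Laplace's equation, with a Neumann condition for the $L$-component and a Dirichlet condition for the $L^\perp$-component. Let $\mathcal A$ be the space of linear maps $\RR^n\to\cU$ that send $\RR^m$ into $L$. Solutions with $\|\nabla h\|_{L^2}\le c$ are smooth and satisfy, for all $A\in\mathcal A$,
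\begin{equation}\label{reg}
\|\nabla h-A\|_{C^l(B^+_{3/4})}\le c_l\|\nabla h-A\|_{L^2(B_1^+)},\qquad
\|\partial_yh\|_{C^l(B^+_{3/4})}\le c_l\|\partial_yh\|_{L^2(B_1^+)}.
\end{equation}
Indeed, difference quotients in $y$ solve a linear system close to the linearized one, so they obey a $W^{1,p}$ estimate with $p>n$. The system then controls $\partial_r^2h$, and Schauder theory applies. If $\nabla h$ is small, then $h$ is analytic up to the boundary (\cite[Chapter 6]{Mor}).

If $\nabla h$ is small, the book of $h$ is also stationary. This is because $\cU$-valued variations generate all normal variations of each sheet, and $L$-valued variations generate all normal variations of the common boundary.

\subsection{A Stopping Time}
Fix a small $\eps_0>0$. By Allard's theorem there is $\delta_0>0$ such that $\bd_4(V,\bC)<\delta_0$ implies that $V$ is a multiplicity one graph over $\bC$ in $B_{39/10}\cap\{|x|>\eps_0\}$, with $C^2$ norm at most $\eps_0$.

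Let $V$ be defined in $B_{16}$ and very close to $\bC$ there. For $y\in\overline{D_3}$ we say that the scale $2$ is \emph{reached with centre} $0$. If the scale $2\rho$ is reached with centre $a$, and
\[
|a'-a|<\rho,\qquad\bd_4(\eta_{(a',y),\rho\,*}V,\bC)<\delta_0,
\]
we say that $\rho$ is reached with centre $a'$. This is the \emph{moving} construction. In the \emph{fixed} construction only the centre $0$ is allowed. Both can be carried out with uniform constants for all cones near $\bC$.

There is $\delta_1>0$ with the following property. If $\rho$ is reached with centre $a$ and
\begin{equation}\label{P}
\int_{B_{3\rho}(a,y)}\dist^2(X-a,\spt\|\bC\|)\,d\|V\|<\delta_1\rho^{n+2},
\end{equation}
then $\rho/2$ is reached with centre $a$. To see this, rescale and let $\delta_1\to0$. Any limit is supported in $\bC$ and has multiplicity one away from the axis, so it equals $\bC$ by the Constancy Theorem.

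Let $\lambda_0(y)$ be the infimum of the scales reached at $y$. It is upper semicontinuous. Define
\[
\lambda(y)=\max_{y'}\big(\lambda_0(y')-|y-y'|\big),\qquad\Omega=\{(r,y):\lambda(y)<r<4,\ |y|<3\},\qquad\mu=\lambda\,dy .
\]
The function $\lambda\ge\lambda_0$ is $1$-Lipschitz.

\begin{lemma}\label{graph}
There is an admissible $u$ on $[0,4)\times D_3$, with $|\nabla u|\le c\eps_0$, such that:
\begin{enumerate}
\item $u$ is smooth in $\Omega$ and $\divr DF(\nabla u)=0$ there.
\item In $\{|x|<3,\ |y|<3\}$, $V$ is the sum of the multiplicity one sheets $U_i^u(\Omega)$ and $V\res\cB$, where the \emph{core} $\cB$ lies in $\{|x-\kappa(u(0,y))|\le\frac32\lambda(y)\}$.
\item The part of $\cB$ over $D_{\lambda(y)/2}(y)$ has mass at most $c\lambda(y)^n$, and the part over $\{\lambda=0\}$ has mass zero.
\item In the fixed construction, $|u|\le c\eps_0r$ on $\Omega$, and $|x|\le2\lambda(y)$ on $\cB$.
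\end{enumerate}
Moreover $\sup\lambda\to0$ and $\int|\nabla u|^2\to0$ as $V\to\bC$.
\end{lemma}

\begin{proof}
Let $\rho$ be reached at $y$ with centre $a$. Over $(\rho/4,7\rho/2)\times D_\rho(y)$ the sheets of $V$ have the form $x_i=a+s_i\omega_i+g_i(s_i,\cdot)$, with $\rho^{-1}|g_i|+|\nabla g_i|\le c\eps_0$. We select one point on each sheet by the $N$ equations
\[
\big(x_i-\kappa(x_1,\dots,x_N)\big)\cdot\omega_i=r .
\]
For $g=0$ this is a linear system in the $s_i$, with invertible matrix $\delta_{ij}-\omega_i\cdot\omega_j/N$ and solution $s_i=r$. So for $\rho/2<r<3\rho$ there is a unique solution, and it is smooth. Put $u_i=x_i-r\omega_i$. Then $u\in\cU$ and $\rho^{-1}|u-a|+|\nabla u|\le c\eps_0$.

Centres at consecutive scales differ by at most $c\eps_0\rho$, so the sheets at consecutive scales continue one another. By uniqueness the local definitions of $u$ agree. Every $r$ with $(r,y)\in\Omega$ lies in $[\rho,2\rho)$ for a scale $\rho$ reached at $y$. Thus $u$ is defined and $c\eps_0$-Lipschitz on $\overline\Omega$, with $|o(u)|\le c\eps_0r$. For $r<\lambda(y)$ set
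\[
u(r,y)=\kappa\big(u(\lambda(y),y)\big)+\frac r{\lambda(y)}\,o\big(u(\lambda(y),y)\big).
\]
Now (1), (2) and (4) follow from the construction. The mass bound in (3) follows from monotonicity, and the core over $\{\lambda=0\}$ lies in a Lipschitz graph of dimension $n-1$. The last assertion follows from Allard's theorem.
\end{proof}

On the sheets, and on the book of any function with gradient at most $c\eps_0$,
\begin{equation}\label{tilt}
c^{-1}|\partial_yu|^2\le\sum_it(U_i^u)\le c|\partial_yu|^2,\qquad|x^\perp|\le c(|u|+r|\nabla u|).
\end{equation}

We call $y$ a \emph{stopping point} if $\rho:=\lambda(y)=\lambda_0(y)>0$. If $a$ is a centre at this scale, put
\begin{gather*}
Q_y=\{|x-a|<40\rho\}\times D_{3\rho}(y),\qquad A_y=(20\rho,30\rho)\times D_{15\rho}(y)\subset\Omega,\\
e(y)=\int_{Q_y}t\,d\|V\|+\int_{A_y}|\nabla u|^2 .
\end{gather*}
If $\lambda(y)>0$, any maximizer $y'$ in the definition of $\lambda(y)$ is a stopping point with $|y-y'|<\lambda(y')$, and $\lambda$ increases with slope one along the segment from $y$ to $y'$. By Vitali's lemma, each $\Sigma\subset D_2$ therefore has a \emph{covering family} of such stopping points $y_l$, with $\rho_l=\lambda(y_l)$. By this we mean that the $D_{3\rho_l}(y_l)$ are disjoint and the $D_{15\rho_l}(y_l)$ cover $\Sigma\cap\{\lambda>0\}$. The sets $A_{y_l}$ then have bounded overlap, and
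\begin{equation}\label{cover}
\int_\Sigma\lambda^p\,dy\le c\sum_l\rho_l^{m+p}\qquad(p=1,2,3).
\end{equation}

\begin{lemma}\label{stop}
Let $y_j$ be stopping points for varifolds $V_j$ and cones $\bC_j\to\bC$, with scales $\rho_j$ and centres $a_j$. Suppose that $\rho_j^{-n}e(y_j)\to0$. Rescale about $(a_j,y_j)$ so that $\rho_j=1$. Then a subsequence of the $V_j$ converges in $Q_0$ to $W\times\RR^m$, where $W$ is a net for $\bC$. The functions $u$ converge uniformly on $A_0$ to a constant $u^*\in\cU$, and $o(u^*)$ is the offset of the centred translate of $W$. Moreover $W\ne\bC_0$, and in the moving construction $W$ is not a translate of $\bC_0$.
\end{lemma}

\begin{proof}
A subsequential limit has $t=0$, so it is a product $W\times\RR^m$. For $|x|>10$ the convergence is smooth with multiplicity one, so there $W$ consists of $N$ segments. The functions $u$ converge on $A_0$ to a constant $u^*$, so these segments lie on the lines $u_i^*+\RR\omega_i$. Prolonging them gives a net.

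If $W=\bC_0+a'$, then $|a'|\le c\eps_0$, since scale $1$ is reached with centre $0$. If $a'$ is an allowed centre, scale $1/2$ is then reached for large $j$. This contradicts the definition of a stopping point.
\end{proof}

\begin{corollary}\label{coerce}
Under hypothesis \textup{(a)} or \textup{(b)} of Theorem \ref{one}, every stopping point of the moving construction satisfies $e(y)\ge c^{-1}\lambda(y)^n$.
\end{corollary}

\begin{proof}
Otherwise Lemma \ref{stop} gives a net $W$ that is not a translate of $\bC_0$. This is impossible in case (a).

In case (b), $W$ is not a pair of disjoint lines: that would require $k\ge2$, and moving the lines in the opposite direction would contradict \eqref{onesided}. So $W$ has a trivalent vertex, by Lemma \ref{nets}. Near it the $V_j$ have density less than $2$ and no triple junctions. By stratification their singular sets there have dimension at most $n-2$. By Sard's theorem, almost every slice $y=\text{const}$ then meets a small ball about the vertex in a compact $1$-manifold with three boundary points, which is impossible.
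\end{proof}

\subsection{Estimates on the Sheets}
The next lemma shows that the derivatives along the axis control all derivatives. We also apply it after rescaling. Write $d=r-\lambda(y)$.

\begin{lemma}\label{hardy}
Let $0<s<s'\le2$. Let $h$ be smooth on $B_{s'}^+$, with $\divr DF(\nabla h)=0$ and $|\nabla h|+|\nabla^2h|\le1$, and put $w=u-h$. Then, with $c$ depending also on $s$ and $s'$,
\[
\int_{\Omega\cap B_s^+}d^2|\nabla w|^2\le c\int_{\Omega\cap B_{s'}^+}|w|^2,\qquad
\int_{\Omega\cap B_s^+}|\nabla w|^2\le c\int_{\Omega\cap B_{s'}^+}(|\partial_yw|^2+|w|^2).
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off function. When $d$ appears in a test function, we first use $(d-\sigma)_+$ and then let $\sigma\to0$. Testing the difference of the two systems with $d^2\chi^2w$ gives the first inequality.

Differentiating the systems in $y_a$ gives
\[
\divr\big(D^2F(\nabla u)\nabla\partial_aw\big)=\divr\big((D^2F(\nabla h)-D^2F(\nabla u))\nabla\partial_ah\big),
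\]
and the field on the right is $O(|\nabla w|)$. Test this with $d^2\chi^2\partial_aw$. The non-divergence form of the systems also gives $|\partial_r^2w|\le c(|\nabla\partial_yw|+|\nabla w|)$. Together these yield
\[
\int_\Omega d^2\chi^2|\nabla^2w|^2\le c\int_{\Omega\cap\spt\chi}(|\partial_yw|^2+d^2|\nabla w|^2).
\]
Finally apply Hardy's inequality $\int_\lambda^\infty g^2dr\le4\int_\lambda^\infty d^2|g'|^2dr$ to $g=\chi\partial_rw$, and use the first inequality.
\end{proof}

\section{$L^2$ Estimates and Excess Improvement}

In this section $V$ is defined in $B_{16}$, is sufficiently close to $\bC$, and has $\Theta_V(0)\ge N/2$. We use the fixed construction.

\begin{lemma}\label{L2}
Let $\bC'\in\cC_N$ be sufficiently close to $\bC$. Use coordinates in which its axis is $\RR^m$, and construct $u$ and $\lambda$ relative to $\bC'$. Put $E^2=\int_{B_{12}}\dist^2(X,\spt\|\bC'\|)\,d\|V\|$. Then
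\[
\big(\Theta_V(0,1)-\tfrac N2\big)+\int_{B_1}t\,d\|V\|+\int_{\Omega\cap B_2^+}|u|^2+\int_{\Omega\cap B^+_{3/4}}|\nabla u|^2\le cE^2 .
\]
\end{lemma}

\begin{proof}
The bound for $|u|^2$ follows from Lemma \ref{graph}(4). At a stopping point \eqref{P} fails, so \eqref{cover} gives $\int_{D_2}\lambda^3\le cE^2$. Using Lemma \ref{hardy} with $h=0$ where $r>2\lambda$, we get $\int_{\Omega\cap B_{7/4}^+}r^2|\nabla u|^2\le cE^2$. By \eqref{tilt} and Lemma \ref{graph}(3),(4),
\[
\int_{B_{3/2}}|x^\perp|^2d\|V\|\le cE^2 .
\]

Let $\phi=\zeta^2(|X|)$, where $\zeta$ is smooth and non-increasing, equals $1$ on $[0,1]$ and vanishes beyond $3/2$. Put $g=|x|^2\phi'/|X|$. The first variation formula for the field $\phi x$ reads
\[
\int\big(\phi(1+t)+g\big)\,d\|V\|=\int\frac{\phi'}{|X|}\,x^\perp\cdot X^\perp\,d\|V\| .
\]
Subtract the same identity for $\bC'$, and use $|X^\perp|\le|x^\perp|+|y|\sqrt t$ and Young's inequality. This gives
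\[
\frac12\int\phi t\,d\|V\|+\int\phi\,d(\|V\|-\|\bC'\|)\le cE^2+\Big|\int g\,d(\|V\|-\|\bC'\|)\Big| .
\]
The function $g$ depends only on $(|x|,y)$, and its $j$-th derivative in $|x|$ is $O(|x|^{2-j})$ for $j\le2$. The core, and the part of $\bC'$ with $r<\lambda$, therefore contribute $O(\int\lambda^3)$. On $\Omega$ we have $|r\omega_i+u_i|=r+\omega_i\cdot u_i+O(|u|^2/r)$. Since $\sum\omega_i\cdot u_i=0$, the linear terms cancel, and
\[
\sum_ig(U_i^u)J(\nabla U_i^u)=Ng(r,y)+O(|u|^2+r^2|\nabla u|^2).
\]
So the right-hand side above is at most $cE^2$. By monotonicity,
\[
\int\phi\,d(\|V\|-\|\bC'\|)\ge c^{-1}\big(\Theta_V(0,1)-N/2\big)\ge0 .
\]
This bounds the first two terms in the lemma. The last term is bounded by \eqref{tilt} and Lemma \ref{hardy}.
\end{proof}

Fix a small compact neighbourhood of $\bC$ in $\cC_N$. Let $E_V(\rho)^2$ be the minimum, over cones $\bC'$ in this neighbourhood, of $\rho^{-n-2}\int_{B_\rho}\dist^2(X,\spt\|\bC'\|)\,d\|V\|$. The minimizers for $\rho=12$ converge to $\bC$ as $V\to\bC$.

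\begin{lemma}[Excess Improvement]\label{improve}
If $\bC$ is one-sided, then
\[
E_V(1/4)^2\le\tfrac12E_V(12)^2+c\big(\Theta_V(0,12)-\Theta_V(0,1/4)\big).
\]
\end{lemma}

\begin{proof}
Suppose the inequality fails, with $c=j$, for a sequence $V_j\to\bC$. Put $E_j=E_{V_j}(12)>0$. Rotate so that the minimizing cones $\bC_j\to\bC$ have axis $\RR^m$, and construct $u_j$, $\lambda_j$ relative to $\bC_j$. Since $E_{V_j}(1/4)\le cE_j$, the monotonicity formula gives
\begin{equation}\label{diss}
\int_{B_{12}\setminus B_{1/4}}|X^\perp|^2d\|V_j\|=o(E_j^2).
\end{equation}

\step1{The Blow-Up}
By Lemma \ref{L2}, a subsequence of $u_j/E_j$ converges smoothly on compact subsets of $B_2^+\cap\{r>0\}$ to a harmonic $\cU$-valued function $v$, and $v\in W^{1,2}(B^+_{3/4})$. By \eqref{diss}, the harmonic function $v-r\partial_rv-y\cdot\partial_yv$ vanishes on an open set. So $v$ is homogeneous of degree one.

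The gradient bound in Lemma \ref{L2}, integrated in $r$, also gives
\begin{equation}\label{trace}
\int_{D_{1/2}}\sup_{\lambda_j(y)\le r\le1/4}|u_j(r,y)|^2dy\le cE_j^2 .
\end{equation}
In the same way, $u_j(s_j(y),y)/E_j\to v(0,y)$ in $L^2(D_{1/2})$ whenever $s_j\ge\lambda_j$ are measurable and tend to zero uniformly.

\step2{Non-Concentration}
Take a covering family $(y_l)$ for $D_{2/5}$, suppressing the index $j$. Call $l$ \emph{$\gamma$-light} if $e(y_l)<\gamma\rho_l^n$, and \emph{$\gamma$-heavy} otherwise. By Lemma \ref{L2},
\begin{equation}\label{heavy}
\sum_{\gamma\text{-heavy}}\rho_l^n\le c\gamma^{-1}E_j^2 .
\end{equation}
The only net with offset zero is $\bC_0$. So Lemma \ref{stop} gives $\gamma_0>0$ such that, for large $j$, we have $|u_j|\ge\gamma_0\rho_l$ on $A_{y_l}$ whenever $l$ is $\gamma_0$-light. By \eqref{trace} and \eqref{heavy}, $\sum\rho_l^{n+1}\le cE_j^2$. Since $\sum\rho_l^{n-1}\le c$, it follows that
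\begin{equation}\label{sum}
\sum_l\rho_l^n\le cE_j,\qquad\int_{D_{2/5}}\lambda_j^3=o(E_j^2).
\end{equation}
Together with \eqref{trace}, this gives for small $\sigma>0$
\begin{equation}\label{nonconc}
\int_{B_{1/4}\cap\{|x|<\sigma\}}\dist^2(X,\spt\|\bC_j\|)\,d\|V_j\|\le(c\sigma+o(1))E_j^2 .
\end{equation}

\step3{The Component $o(v)$}
Let $\sigma>0$. By Lemma \ref{stop} and \eqref{onesided}, there is $\gamma>0$ such that, for large $j$,
\[
|o(u_j)|\le b\cdot o(u_j)+\sigma\rho_l\quad\text{on }A_{y_l}\text{ for every $\gamma$-light }l .
\]
For every $l$ we have $|u_j|\le c\rho_l$ on $A_{y_l}$. If $\lambda_j(y)>0$, put $s_j(y)=25\rho_l$, where $l$ is the first index with $y\in D_{15\rho_l}(y_l)$. If $\lambda_j(y)=0$, put $s_j(y)=0$ and note that $u_j(0,y)=0$. By \eqref{heavy} and \eqref{sum},
\[
\int_{D_{2/5}}\big(|o(u_j)|-b\cdot o(u_j)\big)_+(s_j(y),y)\,dy\le c\sigma E_j+c\gamma^{-1}E_j^2 .
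\]
Divide by $E_j$, and let $j\to\infty$ and then $\sigma\to0$. We obtain $|o(v)|\le b\cdot o(v)$ almost everywhere on $\{r=0\}$.

Let $\chi$ be a radial cut-off function and write $o=o(v)$. Harmonicity gives $\int\nabla o\cdot\nabla(r\chi)=0$. Since $o$ and $r$ are both homogeneous of degree one, $\nabla o\cdot\nabla(r\chi)=\nabla(\chi o)\cdot\nabla r$. Hence $\int\chi\,o(0,y)\,dy=0$, and the preceding inequality forces $o(0,y)=0$. By odd reflection, $o(v)=r\beta$ for some $\beta\in L^\perp$.

\step4{The Component $\kappa(v)$}
Let $e\in\RR^{k+1}\cong L$. Let $\phi$ be smooth, compactly supported in $B^+_{1/3}$, and independent of $r$ near $r=0$. Test the stationarity of $V_j$ with a field that equals $\phi(r,y)e$ at the points $U_i^{u_j}(r,y)$ and equals $\phi(0,y)e$ near the axis.

On the core its divergence is $O(\sqrt t)$. By \eqref{sum} and Lemma \ref{L2}, the core contributes $O(E_j^{3/2})$. By \eqref{F}, the sheets contribute $\int_\Omega\nabla u_j\cdot\nabla(\phi e)+O(E_j^2)$. In the limit, $\kappa(v)$ satisfies the Neumann condition weakly. By even reflection and homogeneity, $\kappa(v)=Ay$ for a linear map $A$.

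\step5{A Better Cone}
Since $\beta\in L^\perp$, we can move the directions of $\bC_j$ by $E_j\beta+o(E_j)$ while keeping their sum zero. We then apply the rotation generated by $(x,y)\mapsto E_j(Ay,-A^Tx)$, and call the resulting cone $\bC_j'$. It lies within $cE_j$ of $\bC_j$, and its blow-up relative to $\bC_j$ is $v$. Smooth convergence away from the axis and \eqref{nonconc} give $E_{V_j}(1/4)=o(E_j)$. This is a contradiction.
\end{proof}

\section{The Measure of the Gaps}

In this section we assume hypothesis (a) or (b) of Theorem \ref{one} and use the moving construction. We write $\nabla u$ for the gradient of the function of Lemma \ref{graph} on the whole half-ball.

\subsection{Comparison With an Exact Solution}

\begin{lemma}\label{G}
There is a function $G$, with $|G|\le c$ and vanishing outside $\{r\le c\lambda(y)\}$, such that $\int DF(\nabla u)\cdot\nabla\phi=\int G\cdot\nabla\phi$ for all admissible Lipschitz $\phi$ with compact support in $B^+_{3/2}$.
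\end{lemma}

\begin{proof}
Let $\bar\phi(y)$ be the mean of $\kappa(\phi)$ over $(0,\lambda(y))\times D_{\lambda(y)/10}(y)$, with $\bar\phi(y)=\phi(0,y)$ where $\lambda(y)=0$. Writing this as an integral over a fixed box shows that $\bar\phi$ is Lipschitz. It also shows that $|\nabla\bar\phi(y)|$ is at most $c$ times the mean of $|\nabla\phi|$ over the box at $y$.

Put $\phi'=\phi+\chi(r/\lambda)(\bar\phi-\phi)$, where $\chi=1$ on $[0,3]$ and $\chi=0$ beyond $4$. Cover $\{\lambda>0\}$ by balls $D_{\lambda(y)/10}(y)$ whose fivefold enlargements have bounded overlap. Over each ball apply Poincar\'e's inequality, using that $o(\phi)$ vanishes on $\{r=0\}$, and Lemma \ref{graph}(3). This gives
\[
\int|\nabla(\phi'-\phi)|+\int_{\{r<\lambda\}}|\nabla\phi'|+\int_\cB|\nabla\bar\phi|\,d\|V\|\le c\int_{\{r\le c\lambda\}}|\nabla\phi| ,
\]
where on $\cB$ we read $|\nabla\bar\phi|$ as the local Lipschitz constant.

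There is a compactly supported Lipschitz field that equals $\bar\phi(y)$ on the tube in Lemma \ref{graph}(2) and equals $\phi'_i(r,y)$ at $U_i^u(r,y)$. The two prescriptions are compatible because $\phi'=\bar\phi$ for $r\le3\lambda$. Stationarity of $V$ gives
\[
\Big|\int_\Omega DF(\nabla u)\cdot\nabla\phi'\Big|\le c\int_\cB|\nabla\bar\phi|\,d\|V\| .
\]
Hence $|\int DF(\nabla u)\cdot\nabla\phi|\le c\int_{\{r\le c\lambda\}}|\nabla\phi|$, and the Hahn--Banach theorem provides $G$.
\end{proof}

In the next lemma a ball $D_\rho(y_0)\subset D_{3/2}$ has been rescaled to $D_1$. Under this rescaling $\mu$ is divided by $\rho^n$.

\begin{lemma}\label{compare}
Put $M=\mu(D_1)$. There is a solution $h$ on $B_1^+$ such that $w=u-h$ satisfies
\begin{gather}
\int_{B_1^+}|\nabla w|^2\le cM,\qquad\int_{B_1^+}|w|^2\le cM^{1+1/n},\label{w}\\
\int\chi^2|\nabla w|^2\le c\int\chi^2|G|^2+c\int|\nabla\chi|^2|w|^2\label{cacc}
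\end{gather}
for every Lipschitz $\chi$ with compact support in $B_1^+$.
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection, in $L^2$ of the half-space, onto the gradients of admissible functions. Reflect the $L$-component evenly and the $L^\perp$-component oddly. Then $P$ is given by Riesz transforms, so it is bounded on $L^p$ for $p=2n/(n+1)$.

Write $DF(q)=q+R(q)$, where $R$ has small Lipschitz constant. The equation
\[
\nabla w=P\big[\mathbf 1_{B_1^+}\big(G-R(\nabla u)+R(\nabla u-\nabla w)\big)\big]
\]
has a solution in $L^2\cap L^p$ by the contraction principle. For $s=2$ and $s=p$ it satisfies $\|\nabla w\|_{L^s}\le c\|G\|_{L^s(B_1^+)}\le cM^{1/s}$. By Lemma \ref{G}, $h=u-w$ is a solution.

Normalize $\kappa(w)$ to have mean zero on $B_1^+$. The Sobolev--Poincar\'e inequality then gives \eqref{w}. Testing the difference of the equations for $u$ and $h$ with $\chi^2w$ gives \eqref{cacc}.
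\end{proof}

Call $D_\rho(y_0)\subset D_{3/2}$ \emph{$\eta$-flat} if $\mu(D_\rho(y_0))+\int_{B_\rho^+(y_0)}|\nabla u|^2\le\eta^2\rho^n$.

\begin{lemma}\label{flat}
Let $\alpha\in(0,1]$, $|y_0|\le1$ and $\rho\le1/2$. Suppose that $\int_{B^+_{3/2}}|\nabla u|^2\le\eps^2$, and that $\mu(D_s(y_0))\le\eps^2s^{n+\alpha}$ for all $s\in[\rho,1/2]$. Then $D_\rho(y_0)$ is $c_\alpha\eps$-flat.
\end{lemma}

\begin{proof}
Put $Y(s)^2=\min_{A\in\mathcal A}s^{-n}\int_{B_s^+(y_0)}|\nabla u-A|^2$. The gradient of a solution at a boundary point lies in $\mathcal A$. So \eqref{reg} and \eqref{w} give
\[
Y(\theta s)\le c\theta Y(s)+c\theta^{-n/2}\eps s^{\alpha/2}.
\]
Fix $\theta$ with $c\theta\le1/2$. The sum of $Y(s)$ over the scales $s=\theta^j/2\ge\rho$ is then at most $c_\alpha\eps$. The minimizing maps at consecutive scales differ by at most $cY(s)$, so they all have norm at most $c_\alpha\eps$.
\end{proof}

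\subsection{The Doubling Inequality}

\begin{lemma}\label{key}
There is a constant $c_*$ with the following property. For each $\theta\in(0,1/32)$ there are $\eta_\theta,c_\theta>0$ such that, if $D_\rho(y_0)$ is $\eta$-flat and $\eta\le\eta_\theta$, then
\[
\mu(D_{\rho/32}(y_0))\le c_*\theta^{-n}\mu(D_{\theta\rho}(y_0))+c_\theta\eta^{1/n}\mu(D_\rho(y_0)).
\]
\end{lemma}

\begin{proof}
Rescale to $D_1$ and take $M\le\eta^2$, $h$ and $w$ from Lemma \ref{compare}. After translating $V$ in $x$, \eqref{reg} gives $\|h\|_{C^3(B^+_{3/4})}\le c\eta$. In particular, the book of $h$ is stationary there.

Since $\lambda$ and $w$ are Lipschitz, $\lambda\le cM^{1/n}$ on $D_{7/8}$ and $|w|\le c\eta^{1/n}$ on $B^+_{3/4}$. So the core over $D_{2/3}$ lies in $\{|x|\le c\eta^{1/n}\}$, and its mass is at most $cM$. Taking $\chi$ in \eqref{cacc} to be $r$ times a cut-off function gives
\begin{equation}\label{small}
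\int_{B^+_{3/4}}(|w|^2+r^2|\nabla w|^2)\le cM^{1+1/n}.
\end{equation}
Let $V'$ be the sum of $V\res\cB$ and the sheets $U_i^w(\Omega\cap B^+_{3/4})$. Thus $V'$ is obtained from $V$ by subtracting $h$ from the sheets and leaving the core alone. For $A\subset D_{1/2}$ define
\[
\tau(A)=\int_{\{|x|<1/8,\ y\in A\}}t\,d\|V'\| .
\]

\step1{A Test Field}
Let $\vartheta$ be smooth and non-increasing, equal to $1$ on $[0,1/2]$ and to $0$ beyond $1$. Put
\[
f(s)=\int_{\theta/2}^{1/2}\sigma^{-n-1}\vartheta(s/\sigma)\,d\sigma,\qquad\psi(y)=f(|y|)\,y .
\]
Then $f'\le0$ and
\begin{equation}\label{f}
nf+sf'=(2/\theta)^n\vartheta(2s/\theta)-2^n\vartheta(2s).
\end{equation}
Let $\chi$ be smooth, equal to $1$ on $[0,1/8]$ and to $0$ beyond $1/4$. Define
\[
\xi=\big(-\chi(|x|)(\divr\psi)\,x,\ (s\chi)'(|x|)\,\psi\big),\qquad
\zeta=\big(-r\chi(r)\divr\psi,\ (r\chi)'(r)\,\psi\big).
\]
The field $\zeta$ on the half-space is divergence-free and tangent to $\{r=0\}$, and $\xi\circ U_i^0=dU_i^0(\zeta)$.

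\step2{Almost Stationarity of $V'$}
We claim that
\begin{equation}\label{almost}
|\delta V'(\xi)|\le c_\theta\eta M .
\end{equation}
Let $Z=(Z_i)$ be compactly supported Lipschitz maps into $\RR^{n+k}$ that agree on $\{r=0\}$, and write
\[
\delta_g(Z)=\sum_i\int DJ(\nabla U_i^g)\cdot\nabla Z_i .
\]
Let $g=0$ or $g=h$, and put $\Xi_i^g=dU_i^g(\zeta)$. The book of $g$ is stationary, so $\delta_g=0$. This remains true when the book is reparametrized by the flow of $\zeta$. Differentiating along that flow gives
\[
\sum_i\int D^2J(\nabla U_i^g)[\nabla\Xi_i^g,\nabla w_i]=0 .
\]
Now take $Z_i=\xi\circ U_i^w-\xi\circ U_i^0$, so that $|\nabla Z|\le c_\theta(|w|+|\nabla w|)$. By the identities just noted,
\begin{align*}
\delta_{g+w}(\Xi^g+Z)=\sum_i\int\Big\{&\big[DJ(\nabla U_i^g+\nabla w_i)-DJ(\nabla U_i^g)-D^2J(\nabla U_i^g)\nabla w_i\big]\cdot\nabla\Xi_i^g\\
&+\big[DJ(\nabla U_i^g+\nabla w_i)-DJ(\nabla U_i^g)\big]\cdot\nabla Z_i\Big\}.
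\end{align*}
Both terms of the integrand are of second order in $(w,\nabla w)$. They depend smoothly on $\nabla U_i^g$ and $\nabla\Xi_i^g$, which change by $O(\eta)$ when $g=0$ is replaced by $g=h$. By \eqref{w},
\begin{equation}\label{transplant}
\big|\delta_u(\Xi^h+Z)-\delta_w(\xi\circ U^w)\big|\le c_\theta\eta M .
\end{equation}

The maps
\[
\Xi_i^h+Z_i-\xi\circ U_i^u=dh_i(\zeta)+\xi\circ U_i^w-\xi\circ U_i^u
\]
have Lipschitz constant at most $c_\theta\eta$. They define a field on the book of $u$. Extend it to a compactly supported field $\xi'$ on $\RR^{n+k}$ with Lipschitz constant at most $c_\theta\eta$. Then $\delta V(\xi+\xi')=0$.

In this identity the sheets of $V$ contribute the part of $\delta_u(\Xi^h+Z)$ over $\Omega$. The core contributes $\delta(V\res\cB)(\xi)+O(\eta M)$. Over $\{r<\lambda\}$, a set of measure at most $M$, the two integrands in \eqref{transplant} differ by $O(\eta)$. So \eqref{transplant} also holds with both integrals restricted to $\Omega$, and \eqref{almost} follows.

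\step3{Monotonicity for $\tau$}
Where $|x|<1/8$, \eqref{div} shows that the tangential divergence of $\xi$ is
\[
-(t\divr\psi+T:\nabla\psi)+O(|x^\perp|\sqrt t).
\]
On the core, the error term integrates to $O(\eta^{1/n}M)$. On the sheets it integrates to $O(M^{1+1/(2n)})$, by \eqref{tilt}, \eqref{w} and \eqref{small}.

Where $|x|\ge1/8$ only the sheets are present. The tangential divergence of $\xi$ vanishes on $\bC$, and $\xi$ commutes with reflection in the plane of each half-plane of $\bC$. So on these sheets the divergence is $O(|w|^2+|\nabla w|^2)$, and its integral is $O(M^{1+1/n})$ by \eqref{small}.

Since $T\ge0$ and $f'\le0$,
\[
t\divr\psi+T:\nabla\psi=nft+|y|f'\Big(t+T\big(\tfrac y{|y|},\tfrac y{|y|}\big)\Big)\le(nf+|y|f')\,t .
\]
Combining these facts with \eqref{f} and \eqref{almost}, and using $M\le\eta^2$, we obtain
\begin{equation}\label{mono}
\tau(D_{1/4})\le\theta^{-n}\tau(D_{\theta/2})+c_\theta\eta^{1/n}M .
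\end{equation}

\step4{Comparing $\tau$ With $\mu$}
Take $\eta_\theta$ so small that $\lambda<\theta/4$ on $D_{3/4}$. Apply Lemma \ref{graph}(3) to the core, and \eqref{tilt} and \eqref{cacc} to the sheets. This gives
\begin{equation}\label{upper}
\tau(D_{\theta/2})\le c\mu(D_\theta)+c_\theta M^{1+1/n},
\end{equation}
with $c$ independent of $\theta$.

For the opposite bound, take a covering family $(y_l)$ for $D_{1/32}$. Each $\rho_l$ is at most $cM^{1/n}$. On the sheets of $V$ we have $t\le c|\nabla u|^2\le c|\nabla w|^2+c\eta^2$. Summing Corollary \ref{coerce} over $l$ therefore gives
\[
\sum_l\rho_l^n\le c\int_{\cB\cap\{|y|<1/16\}}t\,d\|V\|+c\int_{\Omega\cap B^+_{1/16}}|\nabla w|^2+c\eta^2\sum_l\rho_l^n .
\]
The sum is finite, so the last term can be absorbed. By Lemma \ref{hardy} with radii $1/16$ and $1/10$, together with \eqref{tilt} and \eqref{w}, the other two terms are at most $c\tau(D_{1/4})+cM^{1+1/n}$. By \eqref{cover},
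\begin{equation}\label{lower}
\mu(D_{1/32})\le c\tau(D_{1/4})+cM^{1+1/n}.
\end{equation}
The lemma follows from \eqref{mono}, \eqref{upper} and \eqref{lower}.
\end{proof}

\section{Proofs of the Main Theorems}

\subsection{Proof of Theorem \ref{two}}
Dilate by $12$ and put $\rho_j=12\cdot48^{-j}$. Let
\[
e_j=E_V(\rho_j)^2,\qquad h_j=\Theta_V(0,\rho_j)-N/2\ge0,
\]
and let $\bC_j$ be a minimizer for $e_j$. Suppose that, for all $j\le j_0$, the rescaling of $V$ by $48^j$ is close enough to $\bC$ for Section 4 to apply. For these $j$, Lemmas \ref{L2} and \ref{improve} give
\[
h_{j+1}\le ce_j,\qquad e_{j+1}\le\tfrac12e_j+c(h_j-h_{j+1}),
\]
and trivially $e_{j+1}\le ce_j$. Summing, we find that $S_i=\sum_{j=i}^{j_0+1}e_j$ satisfies
\[
S_i\le c(e_i+h_i)\le ce_{i-1}=c(S_{i-1}-S_i).
\]
Hence $e_j\le c\rho_j^{2\alpha}E^2$ for $j\le j_0+1$, with $c$ and $\alpha>0$ independent of $j_0$.

Since $V$ is a graph away from the axis, $\bC_j$ and $\bC_{j+1}$ differ by at most $c\sqrt{e_j}$. So all these cones lie within $cE$ of $\bC$. If $\eps$ is small, the argument given for \eqref{P} shows that the rescaling by $48^{j_0+1}$ is again as close to $\bC$ as required. The iteration therefore continues for all $j$. The cones $\bC_j$ converge, and this proves (1).

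A point $Z\in B_{1/2}$ with $\Theta_V(Z)\ge N/2$ is close to the axis, by upper semicontinuity of density. So (1) applies at $Z$, at a fixed smaller scale, and gives a tangent cone $\bC_Z$. Let $Z$ and $Z'$ be two such points at a small distance $\sigma$. Both $Z+\bC_Z$ and $Z'+\bC_{Z'}$ approximate $V$ in $B_{4\sigma}(Z)$, so in this ball they lie within $c\sigma^{1+\alpha}$ of each other. The same is then true of their axes. Whitney's extension theorem (\cite[Chapter VI]{Stein}) gives (2). \qed

\subsection{Proof of Theorem \ref{one}}
After a fixed dilation we may assume that $V$ is close to $\bC$ in $B_{16}$, and we first describe $V$ in $B_{1/4}$. Use the moving construction. Let $\eps>0$ be a small number, to be fixed below. We are free to take $V$ as close to $\bC$ as we like in terms of $\eps$.

\step1{Decay at the Origin}
Let $\bC'$ be the tangent cone given by Theorem \ref{two}, and let $(a,y)$ be the point of its axis over $y$. By that theorem, the integral in \eqref{P} is at most
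\[
cE^2\big(\rho^{n+2}+(|y|+\rho)^{n+2+2\alpha}\big).
\]
So the scales continue to be reached, with centre $a$, as long as $\rho\ge cE^{2/(n+2)}|y|^{1+2\alpha/(n+2)}$. After renaming $\alpha$, we obtain $\lambda(y)\le cE^{2/(n+2)}|y|^{1+\alpha}$. We may therefore assume that
\begin{equation}\label{origin}
\mu(D_s)\le\eps^2s^{n+\alpha}\quad(0<s\le1),\qquad\int_{B^+_{3/2}}|\nabla u|^2\le\eps^2 .
\end{equation}
By Lemma \ref{flat}, every $D_s$ with $s\le1/2$ is $c\eps$-flat.

Let $\gamma\in(0,1/2)$. We claim that, if $\eps$ is small in terms of $\gamma$, then
\begin{equation}\label{H0}
\mu(D_{s_0/32})\le\gamma\,\mu(D_{s_0})\qquad(0<s_0\le1/2).
\end{equation}
The number $\Phi=\sup_{s\le s_0}s^{-n-\alpha}\mu(D_s)$ is finite by \eqref{origin}. For $s\le s_0$, Lemma \ref{key} gives
\[
(s/32)^{-n-\alpha}\mu(D_{s/32})\le32^{n+\alpha}\big(c_*\theta^\alpha+c_\theta(c\eps)^{1/n}\big)\Phi\le\gamma\Phi,
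\]
provided we choose first $\theta$ and then $\eps$ small. So the supremum is governed by $s\in[s_0/32,s_0]$, and $\Phi\le(32/s_0)^{n+\alpha}\mu(D_{s_0})$. Taking $s=s_0$ in the last display proves \eqref{H0}.

\step2{Propagation}
Let $R\le1$ and $\rho\le R/4$. Suppose that every ball of radius between $\rho$ and $1/2$ contained in $D_R$ is $c\eps$-flat. We claim that, if $\eps$ is small,
\begin{equation}\label{growth}
\mu(D_{R-4\rho})\le2^{-n-1}\mu(D_R).
\end{equation}

Put $f(d)=\mu(D_{R-d})$, with $f(d)=0$ for $d\ge R$, and let $\sigma=1/192$. Suppose first that $2\rho\le d<63R/64$. Take a maximal $\sigma d$-separated set of points $y_l$ on the sphere of radius $R-(1+2\sigma)d$. Then:
\begin{itemize}
\item the balls $D_{d/64}(y_l)$ cover the shell $D_{R-d}\setminus D_{R-(1+\sigma)d}$;
\item the balls $D_{\sigma d}(y_l)$ lie in $D_{R-(1+\sigma)d}$;
\item the balls $D_{d/2}(y_l)$ lie in $D_{R-d/2}$ and have bounded overlap.
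\end{itemize}
Apply Lemma \ref{key} with $\theta=1/96$ to each $D_{d/2}(y_l)$ and sum. For small $\eps$ we get
\begin{equation}\label{shell}
f(d)\le c_1f((1+\sigma)d)+\gamma f(d/2),
\end{equation}
where $c_1$ does not depend on $\gamma$ or $\eps$. For $63R/64\le d\le R$ the same inequality follows from \eqref{H0} with $s_0=R/2$.

Choose $K\ge n+1$ with $c_1(1+\sigma)^{-K}\le1/4$, and take $\gamma=2^{-K-2}$. This fixes $\eps$. Let $\Psi=\sup_{d\ge\rho}d^Kf(d)$. By \eqref{shell}, $d^Kf(d)\le\Psi/2$ for $d\ge2\rho$. Hence $\Psi\le(2\rho)^Kf(0)$, and taking $d=4\rho$ gives \eqref{growth}.

\step3{Vanishing of $\mu$}
Put $\rho_j=2^{-j}/100$, $R_0=1$ and $R_{j+1}=R_j-4\rho_j$, so that $R_j>1/2$. We show by induction that
\[
\mu(D_{R_j})\le\eps^2\rho_j^{n+1}.
\]
We may assume that $\mu(D_{3/2})\le\eps^2\rho_0^{n+1}$, which covers $j=0$. Suppose the bound holds up to index $j$, and let $y\in D_{R_j}$. If $i<j$ and $\rho_{i+1}\le s\le\rho_i$, then $D_s(y)\subset D_{R_i}$. Hence $\mu(D_s(y))\le2^{n+1}\eps^2s^{n+1}$ for all $s\in[\rho_j,1/2]$. By Lemma \ref{flat}, the hypothesis of Step 2 holds for $R_j$ and $\rho_j$, with a constant independent of $j$. Then \eqref{growth} gives the bound for $j+1$.

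It follows that $\lambda=0$ on $D_{1/2}$. There the core has no mass, $V$ is the book of $u$, and $G=0$. So $u$ is a solution on $B^+_{1/2}$ and is analytic up to the boundary. The common boundary of the sheets is the graph of $\varphi(y)=\kappa(u(0,y))$, and $\varphi(0)=0$. By \eqref{reg}, \eqref{tilt} and the bound on $t$ in Lemma \ref{L2},
\[
\|\varphi\|_{C^l(D_{1/4})}\le c_l\|\partial_yu\|_{L^2(B^+_{1/2})}\le c_lE .
\]

Every point of the graph of $\varphi$ has density $N/2$ and lies within $cE$ of the axis. We can therefore repeat the argument at such a point. In the original scale, a bounded number of repetitions covers a neighbourhood of the axis in $B_{1/2}$, and Allard's theorem covers the rest. \qed

\subsection{Proof of Theorem \ref{three}}
A pair of disjoint lines is a net for $\bC$ exactly when $\bC$ is a pair of planes and $k\ge2$. Exclude this case. By Lemma \ref{nets}, the only centred nets other than $\bC_0$ are then the $H_j(s)$ with $|A_j|=1/2$. This proves (2).

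The offset of $H_j(s)$ is $so^j$, where $o_i^j=\sigma_i^jA_j-\omega_i/4$. We compute $|o^j|^2=3/4$, and $o^j\cdot o^l=-1/4$ for $j\ne l$. Since $\sum|A_j|^2=1$, at most two indices $j$ occur. So a large multiple of the sum of the corresponding $o^j$ serves as $b$ in \eqref{onesided}. This proves (1).

For (3) it suffices to construct, near the origin, a stationary integral varifold with tangent cone $\bC$ for which the conclusion of Theorem \ref{one} fails in every neighbourhood of the origin. Its dilations are then the required examples.

Suppose that $\bC=|P_1|+|P_2|$ and $k\ge2$. Let $e$ be a unit vector orthogonal to both planes, and let $(r,y)$ be linear coordinates on $P_2$. Take the sum of $P_1$ and the graph of $e\log(\cos r/\cos y_1)$ over $P_2$. This graph is minimal, being Scherk's doubly periodic surface times $\RR^{n-2}$. The two sheets meet only where $r=y_1=0$, so the singular set has dimension $n-2$.

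Suppose instead that $|A_1|=1/2$, and put $e=2A_1$. Let
\[
M_0=\{(se,y):|s|\le y_1^2\},\qquad\Gamma_\pm=\{(\pm y_1^2e,y)\},
\]
and let $\nu_\pm$ be the outward unit conormal of $M_0$ along $\Gamma_\pm$. By the Cauchy--Kovalevskaya theorem, near the origin there are two minimal submanifolds with boundary $\Gamma_+$ and inward conormals $\frac12\nu_+\pm(A_2+A_3)$. Likewise there are two with boundary $\Gamma_-$ and inward conormals $\frac12\nu_-\pm(A_2-A_3)$. The conormals balance along $\Gamma_\pm$, so the sum of the five pieces is stationary. Its tangent cone at the origin is $\bC$, and it has density $3/2$ at the points of $\Gamma_\pm$ with $y_1\ne0$. \qed

\begin{proof}[Proof of Corollary \ref{hyper}]
Apply Theorems \ref{one}, \ref{two} and \ref{three} to a rescaling of $V$ about $Z$. In Theorem \ref{one}, the four conormals at a point of the common boundary are unit vectors in a two-dimensional space with sum zero. So they form two opposite pairs. Opposite sheets thus join to form $C^1$ stationary hypersurfaces, which are analytic. If $Z$ were an isolated singular point, there would be no triple junctions near it, and this description would give a contradiction.
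\end{proof}

\subsection{Proof of Theorem \ref{four}}
The set in the statement is non-empty, because it contains the configurations formed by $N/2$ distinct lines close to $\RR e$.

Fix a combinatorial type of net, placing a vertex on any component that is a line. Let $p$ denote the positions of the vertices, and let $p_{(i)}$ be the vertex on the $i$-th end. With $m_f$ and $l_f$ the multiplicity and length of a bounded edge $f$, put
\[
\mathcal L(p,\omega)=\sum_fm_fl_f-\sum_i\omega_i\cdot p_{(i)} .
\]
Nets of this type lie in the semialgebraic set where all $l_f>0$ and $\partial_p\mathcal L=0$. By homogeneity in $p$, $\mathcal L$ vanishes on this set. So $\sum p_{(i)}\cdot d\omega_i=0$ on each of its finitely many smooth strata.

There are countably many types. By Sard's theorem, almost every $\omega$ is a regular value of the projections from all of these strata. For such $\omega$, every net satisfies $\sum p_{(i)}\cdot\beta_i=0$ for all $\beta\in L^\perp$. For a centred net we may take $\beta=o$, and we find that $o=0$. Thus all the ends lie on lines through the origin.

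Now use the condition in the theorem. For a unit vector $e'\perp e$, stationarity shows that the sum of $m_f|\tau_f\cdot e'|$, over the edges crossing a generic level set of $x\cdot e'$, does not depend on the level. Here $\tau_f$ is the unit tangent. This sum equals $\frac12\sum|\omega_i\cdot e'|<\sqrt3/2$. Hence every edge has $|\tau_f\cdot e|>1/2$.

Consider a singular point of the net at which $x\cdot e$ is least. All edges leaving it downwards are ends. If there were only one, balancing in the direction $e$ would allow only one upward edge, of multiplicity one, and the point would be regular. So two ends meet there, and the point is the origin. The same holds for a singular point at which $x\cdot e$ is greatest. The origin is therefore the only singular point, and the net is $\bC_0$. \qed

\end{document}
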